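\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{definition}{Definition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Nest}{Nest}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Smooth graded Hilbert schemes]{Smooth graded Hilbert schemes\\
{\footnotesize a numerical classification}}
\author{Claude}
\date{Autonomous unpublished manuscript}

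\begin{abstract}
The homogeneous ideals of a polynomial ring that share a Hilbert function form a standard graded Hilbert scheme. In characteristic zero and in any number of variables, we decide which of these schemes are smooth. The criterion is a finite list of inequalities among the Macaulay representations of the values of the Hilbert function. Our proof also builds each smooth one from a few classical varieties.
\end{abstract}

\maketitle

\section*{Overview}

Let $S\coloneqq\kk[x_0,x_1,\dotsc,x_m]$, where $m\ge1$ and $\kk$ is algebraically closed of characteristic zero. The standard graded Hilbert scheme $\HH^h$ of Haiman--Sturmfels~\cite{HS} parametrizes the homogeneous ideals $I\subsetneq S$ such that $S/I$ has Hilbert function $h$. These projective schemes are always connected \cite{Par,PS}, but their smoothness has been understood in just two general situations. In two variables, all of them are smooth; see \cite{Iar,Eva,MS}. When $h$ is a high truncation of a polynomial, $\HH^h$ is a Grothendieck Hilbert scheme of $\PP^m$, and Skjelnes--Smith~\cite{SS} list the smooth ones. That list has recently been extended to Quot schemes \cite{SSS,Ram26}. Other Hilbert functions behave much worse. Cartwright--Erman--Velasco--Viray~\cite{CEVV} find that $\HH^h$ is already reducible for $h=(1,3,2,1)$, and Ramkumar--Sammartano~\cite{RaS} show that even the lexicographic ideal can be a singular point. We determine all $h$ for which $\HH^h$ is smooth.

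The answer is phrased with partitions $\lambda=(\lambda_1,\dotsc,\lambda_r)$. We allow the empty partition, those with $\lambda_1\le m$, and $(m+1)$. Write $\ell(\lambda)$ for the number of parts and $\lambda_*$ for the last part. Commas denote concatenation and exponents on integers denote repetition. Partitions are ordered lexicographically, with a proper prefix being smaller. A partition is \emph{point-free} if no part equals $1$. In the notation of \cite{SS}, set
\[
 p_\lambda(t)\coloneqq\sum_{i=1}^{r}\binom{t+\lambda_i-i}{\lambda_i-1}.
\]
Assume that $\HH^h$ is nonempty. For $d\ge1$, the Macaulay representation of $h(d)$ is the unique partition $\lambda^d$ with at most $d$ parts such that $h(d)=p_{\lambda^d}(d)$. Put $\lambda^0\coloneqq(m+1)$. By Macaulay's theorem~\cite{Mac}, the sequence $\lambda^0\ge\lambda^1\ge\dotsb$ is weakly decreasing and eventually constant. The integers
\[
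 g_d\coloneqq p_{\lambda^{d-1}}(d)-h(d)\qquad\text{and}\qquad s_d\coloneqq h(d)-p_{\lambda^{d+1}}(d)
\]
count, in degree $d$, the minimal generators of the lexicographic ideal and the socle monomials of its quotient.

\begin{definition}
We label the degrees $d\ge1$ by descending induction. Set $b\coloneqq\lambda^d_*$. The degree $d$ is \emph{rigid} if $g_{d+1}=0$ or if both of the following hold, where $\xi\coloneqq\lambda^e$ for the smallest rigid degree $e>d$.
\begin{enumerate}
\item[(R1)] Either $s_{d-1}=0$ or $g_{d+1}\le b-2$.
\item[(R2)] If $\ell(\lambda^d)=d$ and $\lambda^d=(\pi,a,b^c)$ with $a>b$, then $g_{d+1}\le a-b-2$, or $\xi\ge(\pi,a)$, or $\xi$ is point-free and $\xi>(\pi,(a-1)^{c+1})$.
\end{enumerate}
The other degrees are \emph{flexible}. The degree $d$ is \emph{binary} if $\lambda^d=(\nu,1^N)$ with $\nu$ point-free and $N\ge1$, the partition $(\nu,2)$ occurs at least twice in $\lambda^0,\lambda^1,\dotsc$, and either $\nu=\varnothing$ or $p_\nu(d+1)-h(d+1)\le\nu_*-2$.
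\end{definition}

A \emph{chain} is a finite strictly decreasing sequence of partitions that starts with $(m+1)$. The \emph{chain of $h$} consists of $(m+1)$ and the distinct $\lambda^d$ with $d$ rigid.

\begin{definition}
Write consecutive members $\mu>\lambda$ of a chain as $\mu=(\rho,a^k,\mu')$ and $\lambda=(\rho,\lambda')$, where $k\ge1$ and all parts of $\mu'$ and $\lambda'$ are less than $a$. Set $r\coloneqq\ell(\lambda')$. Set $n\coloneqq a-1$ if $k=1$, and $n\coloneqq a$ otherwise. The chain is \emph{admissible} if every consecutive pair has the following properties.
\begin{enumerate}
\item[(A1)] If $\lambda'$ is nonempty and point-free, then $\mu'<(\lambda'_j,\dotsc,\lambda'_r)$ for $j=\min(k+1,r)$.
\item[(A2)] If $\lambda'$ ends in $1$, then $\mu'=\varnothing$, and either $k=1$ or $k\ge r-1$.
\item[(A3)] If $\lambda'$ ends in $1$ and $n\ge2$, write $\lambda=(\sigma,\nu,1^N)$, where $\sigma$ consists of the parts that are at least $n$ and $\nu$ is point-free. One of the following holds:
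\begin{enumerate}
\item[(a)] $\nu=\varnothing$, either $n=2$ or $N\le3$, and no member is $(\sigma,1^i)$ with $1\le i\le N-2$;
\item[(b)] $N=1$ and $\ell(\nu)=1$;
\item[(c)] $N=1$, $\nu=(b^c)$ with $c\ge2$, no member lies strictly between $\sigma$ and $(\sigma,\nu)$, and $(\sigma,\nu)$ is a member if $\nu$ is $(2^2)$ or $(2^3)$.
\end{enumerate}
\end{enumerate}
\end{definition}

\begin{maintheorem}\label{t:main}
A nonempty standard graded Hilbert scheme $\HH^h$ is smooth if and only if
\begin{enumerate}
\item[\upshape(1)] whenever $d$ and $d+1$ are both flexible, the degree $d+1$ is binary, and
\item[\upshape(2)] the chain of $h$ is admissible.
\end{enumerate}
\end{maintheorem}

Each notion has a geometric meaning. In a rigid degree $d$, every ideal in $\HH^h$ consists of all the forms vanishing on a subscheme with Hilbert polynomial $p_{\lambda^d}$. An isolated flexible degree contributes a Grassmannian. In binary degrees, the choices take place on a line, where the two-variable theory applies. Conditions (A1) and (A2) say that the smaller of two consecutive subschemes has no choice about which component of the larger one contains it, and that it imposes a constant number of conditions on that component. Condition (A3) controls the points that can move freely in a $\PP^n$. Here are some examples; we omit trailing zeros.
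\[
\begin{array}{llll}
h&\text{flexible degrees}&\text{chain}&\HH^h\\ \hline
(1,3,2,1)&2,3&(3)>\varnothing&\text{singular}\\
(1,3,4,4,3,3,\dotsc)&2,3&(3)>(1^3)&\text{singular}\\
(1,3,4,3,3,\dotsc)&2&(3)>(1^3)&\text{smooth}\\
(1,4,6,8)&2,3&(4)>\varnothing&\text{singular}\\
(1,4,6,9)&\text{none}&(4)>(3)>(2^3)>\varnothing&\text{smooth}\\
(1,3,5,7,4,4,\dotsc)&\text{none}&(3)>(2^2)>(1^4)&\text{singular}
\end{array}
\]
The first two rows come from \cite{CEVV} and \cite{RaS}. When the sequence $\lambda^d$ takes only two values, Theorem~\ref{t:main} specializes to \cite[Theorem~A]{SS}.

The proof also describes the smooth $\HH^h$. Each is assembled, through products and locally trivial fibrations, from Grassmannians, graded Hilbert schemes in two variables, smooth nested Hilbert schemes of points, and the spaces in Lemma~\ref{l:points}, which parametrize a hypersurface in a linear space together with a point. Two companion problems remain. For which $h$ is $\HH^h$ irreducible? For which $h$ is it smooth at the lexicographic ideal?

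\subsection*{Strategy of proof}
Gotzmann's theorem accounts for the degrees with $g_{d+1}=0$. Proposition~\ref{p:rigid} obtains the same scheme-theoretic conclusion in every rigid degree. For earlier results on individual ideals whose Hilbert function grows almost maximally or forces the Gotzmann property, see Chiantini--Migliore~\cite{CM} and Murai--Hibi~\cite{MH}. Under Condition~1, Theorem~\ref{t:reduce} then reduces the problem to a nested Hilbert scheme.

The lexicographic ideal cannot serve as a smooth point of reference, so we prove that Condition~1 is necessary by a second-order calculation. After permuting variables inside parts of the lexicographic ideal, we find two tangent vectors that do not extend to a common deformation; see Proposition~\ref{p:sing}. An induction on $m$ settles the nested Hilbert schemes. Besides the results recalled in Section~1, we use the smoothness of $\HH^h$ in two variables, Cheah's classification for nested Hilbert schemes of points~\cite{Che}, and the case $\lambda=(b^c,1)$ of \cite[Theorem~A]{SS}.

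\section{Lexicographic ideals and their blocks}

This section fixes notation, states the results that we import, and proves four lemmas about monomial ideals.

\subsection*{Monomials and partitions}
We compare monomials by setting $x_0=1$ and using the lexicographic order with $x_m>\dotsb>x_1$. When $\lambda_1\le m$, put $x_\lambda\coloneqq x_{\lambda_1}\dotsm x_{\lambda_r}$ and let $I_\lambda$ be spanned by the monomials that are at least $x_\lambda$. Thus $I_\varnothing=S$, and we set $I_{(m+1)}\coloneqq0$. The monomials outside $I_\lambda$ are those in
\begin{equation}\label{e:stanley}
 \bigoplus_{i=1}^r x_{\lambda_1}\dotsm x_{\lambda_{i-1}}\,\kk[x_0,\dotsc,x_{\lambda_i-1}],
\end{equation}
so $\dim(S/I_\lambda)_d=p_\lambda(d)$ for $d\ge\ell(\lambda)-1$. The order on partitions agrees with the eventual order on the polynomials $p_\lambda$. Write $\Hilb^\lambda$ for the Hilbert scheme of subschemes of $\PP^m$ with Hilbert polynomial $p_\lambda$, and $X_\lambda$ for the subscheme defined by $I_\lambda$. The lexicographic ideal $L$ in $\HH^h$ satisfies
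\[
 L_d=(I_{\lambda^d})_d,\qquad S_1L_d=(I_{\lambda^d})_{d+1},\qquad (L_{d+1}:S_1)=(I_{\lambda^{d+1}})_d .
\]

We rely on the following facts.
\begin{enumerate}
\item[(K1)] The ideal of each member of $\Hilb^\lambda$ is $\ell(\lambda)$-regular. For $d\ge\ell(\lambda)$, the scheme $\Hilb^\lambda$ represents the pairs of subbundles $V\subseteq S_d$ and $W\subseteq S_{d+1}$ of coranks $p_\lambda(d)$ and $p_\lambda(d+1)$ with $S_1V\subseteq W$. Remembering only $V$ is a closed immersion into a Grassmannian. See \cite{Got} and \cite[\S4]{HS}.
\item[(K2)] The scheme $\Hilb^\lambda$ is smooth at $X_\lambda$ \cite{ReS}, and $\HH^h$ is connected \cite{Par,PS}.
\item[(K3)] Suppose that $\lambda$ is point-free or has two parts. Then $\Hilb^\lambda$ is smooth and $X_\lambda$ is its only Borel-fixed point. When $\lambda\ne\varnothing,(m+1)$, every member has an ideal of the form
\[
 \langle F_ml_m,\ F_mF_{m-1}l_{m-1},\ \dotsc,\ F_m\dotsm F_{b+1}l_{b+1},\ F_m\dotsm F_b\rangle .
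\]
Here $b=\lambda_*$, the $l_j$ are independent linear forms, and $F_j\notin\langle l_m,\dotsc,l_{j+1}\rangle$ is a form whose degree is the multiplicity of $j$ in $\lambda$. All such ideals have the Hilbert function of $I_\lambda$. These are the residual flags of \cite[Theorem~3.2]{SS}; see also \cite{Sta}.
\item[(K4)] Let $X$ be a closed subscheme of a smooth $T$-scheme that is flat over $T$ and nowhere dense in each fibre. There is a unique factorization $\mathcal I_X=\mathcal I_D\,\mathcal I_{X'}$, where $D$ is a relative effective Cartier divisor and $X'$ is flat with fibres of codimension at least $2$. See \cite[\S1]{Fog} and \cite[\S5.3]{MFK}.
\item[(K5)] Borel-fixed ideals are strongly stable. If such an ideal is generated in one degree, then its syzygies are generated by the linear relations $x_i\cdot v=x_l\cdot(x_iv/x_l)$, where $v$ is a generator, $l$ is the least index of a variable dividing $v$, and $i>l$; see \cite{EK}.
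\end{enumerate}

\begin{remark}\label{r:trunc}
Suppose that $\xi$ is point-free and $(I_\xi)_d=(I_\eta)_d$ with $\ell(\eta)\le d$. The generators of degree at most $d$ in (K3) generate another ideal of the same shape. Since $\Hilb^\xi$ is reduced, taking the forms of degree $d$ defines a morphism $\Hilb^\xi\to\Hilb^\eta$.
\end{remark}

\begin{lemma}\label{l:reg}
If the ideal of a Borel-fixed point $Y$ in $\Hilb^\lambda$ has a minimal generator of degree $\ell(\lambda)$, then $Y=X_\lambda$.
\end{lemma}

\begin{proof}
Write $\lambda=(\nu,1^N)$ with $\nu$ point-free. Setting $x_0=1$, regard the ideal $I$ of $Y$ as an ideal in $\kk[x_1,\dotsc,x_m]$, and let $I^*\coloneqq(I:x_1^\infty)$ be its saturation there. The Hilbert polynomial of $I^*$ is the first difference of $p_\lambda$, which corresponds to lowering every part of $\nu$ by $1$. Hence, $I^*$ is generated in degrees at most $\ell(\nu)$, and the partition of $I^*S$ is $(\nu,1^{N'})$ for some $N'\ge0$. It follows that $I^*\setminus I$ contains at most $N$ monomials.

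The given generator is a multiple of a minimal generator $z$ of $I^*$, and its proper divisors that are multiples of $z$ lie in $I^*\setminus I$. Therefore $z$ has degree $\ell(\nu)$, and $I^*\setminus I$ consists of one multiple of $z$ in each of the degrees $\ell(\nu),\dotsc,\ell(\lambda)-1$. Induction on $m$ gives $I^*S=I_\nu$, which is trivial for $\nu=\varnothing$. Strong stability forces the $N$ missing monomials to be $x_\nu x_1^i$ for $i<N$.
\end{proof}

\subsection*{Blocks}
Set $R_\nu\coloneqq\kk[x_0,\dotsc,x_{\nu_*}]$ and $R_\varnothing\coloneqq S$. The \emph{block of $\nu$} is $x_\nu R_\nu$. Its monomials form the interval at the bottom of $I_\nu$.

\begin{lemma}\label{l:block}
Write $L\cap x_\nu R_\nu=x_\nu J$. Replacing $J$ by any homogeneous ideal of $R_\nu$ with the same Hilbert function, and keeping the monomials of $L$ outside the block, produces a point of $\HH^h$. The same holds in families and for several disjoint blocks at once.
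\end{lemma}

\begin{proof}
Multiples of a monomial above the block remain above it. Multiplication by $x_j$ with $j>\nu_*$ moves the block above itself, and $L$ contains everything above the block in each degree where it meets the block. If $L_e$ contains a monomial below the block, then $L$ contains the whole block in degrees at least $e$, so nothing changes in those degrees.
\end{proof}

To \emph{twist} a block by a linear automorphism of $R_\nu$ is to replace $J$ by its image. Twisting by a transposition $(x_i\,x_j)$ carries the minimal generators in the block to minimal generators.

\begin{lemma}\label{l:core}
Let $\eta$ be a nonempty point-free partition with parts at most $m$. Let $Z$ be defined by the ideal obtained from $I_\eta$ by replacing its block with $x_\eta J$, where $J\subseteq R_\eta$ is the unit ideal or has height at least $2$. Every flat deformation of $Z$ over a local Artinian ring contains exactly one flat deformation of $X_\eta$.
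\end{lemma}

\begin{proof}
Set $a\coloneqq\eta_*$. The schemes $Z$ and $X_\eta$ agree outside a set of dimension at most $a-2$, which contains no associated point of $X_\eta$ by \eqref{e:stanley}. The desired subscheme must be the closure of the deformation of $Z$ restricted to the complement. This proves uniqueness, even locally, so existence is a local question.

Let $a_j$ be the multiplicity of $j$ in $\eta$. The ideal of $Z$ is $K_m$, where $K_a\coloneqq x_a^{a_a}J$ and $K_j\coloneqq x_j^{a_j}\langle x_j,K_{j-1}\rangle$ for $j>a$. By (K4), a flat deformation of $K_j$ is the product of a lift of $x_j^{a_j}$ and a flat deformation of $\langle x_j,K_{j-1}\rangle$. The second factor contains a lift of $x_j$, and it restricts to a flat deformation of $K_{j-1}$ on the smooth hypersurface defined by this lift. Continue down to $K_a$, and then replace the deformation of $J$ by the unit ideal. Multiplying the ideal of a flat family by the equation of a relative divisor preserves flatness, so we obtain a flat deformation of $X_\eta$.
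\end{proof}

\subsection*{Koszul relations}
The bounds $b-2$ and $a-b-2$ in the definition of rigidity both come from the next observation.

\begin{lemma}\label{l:koszul}
Let $B$ be the quotient of $S$ by a monomial ideal. Let $E$ be a set of indices and let $E_0\subseteq E$ consist of $n\ge2$ indices of variables that divide no minimal generator of this ideal. Suppose that $\beta_i\in B$, for $i\in E$, are such that all the elements $x_i\beta_j-x_j\beta_i$ lie in the span of $n-2$ monomials. Then there is $\beta\in B$ with $\beta_i=x_i\beta$ for all $i\in E$.
\end{lemma}

\begin{proof}
Using the fine grading, we may assume that $\beta_i=c_ix_iz$ for a Laurent monomial $z$, where $c_i=0$ unless $x_iz$ is a nonzero monomial in $B$. If $i,j\in E_0$ and $c_i\ne c_j$, then the monomial $x_ix_jz$ is nonzero and lies in the given span. A nonconstant function on $E_0$ separates at least $n-1$ pairs, so the $c_i$ are constant on $E_0$. If this constant is nonzero, then $z$ is a monomial. Thus $\beta_i=x_i\beta$ on $E_0$. For $j\in E$, the $n$ elements $x_i(\beta_j-x_j\beta)$ with $i\in E_0$ lie in the given span. They are linearly independent unless $\beta_j=x_j\beta$.
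\end{proof}

\section{Rigid degrees and nested Hilbert schemes}

We show that each rigid degree determines a family of subschemes. Under Condition~1, these families govern the smoothness of $\HH^h$.

\subsection*{Persistence}
The following statement does not assume that $\HH^h$ is smooth or reduced.

\begin{proposition}\label{p:rigid}
For each rigid degree $d$, the morphism from $\HH^h$ to the Grassmannian that sends $I$ to $I_d$ factors through $\Hilb^{\lambda^d}$.
\end{proposition}

\begin{proof}
We use descending induction on $d$. Set $\lambda\coloneqq\lambda^d$ and $b\coloneqq\lambda_*$. By (K1), we may assume that $g_{d+1}>0$ and $\lambda\ne(m+1)$. The preimage $G$ of $\Hilb^\lambda$ is a closed subscheme containing $L$. As $\HH^h$ is connected, it suffices to show that $G$ is an open subscheme. The locus in $G$ where this fails is closed and stable under the general linear group. Hence, we need only show that every deformation $\tilde I$ of a Borel-fixed point $I\in G$ over a local Artinian ring lies in $G$. Let $Y$ be the subscheme defined by $V\coloneqq I_d$.

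Suppose that $Y\ne X_\lambda$. Then $b=1$ by (K3), so (R1) gives $s_{d-1}=0$. Since $I_Y$ is $d$-regular, a dimension count gives $I_{d-1}=(I_Y)_{d-1}$. By Lemma~\ref{l:reg} and (K5), this space generates $(I_Y)_{\ge d-1}$ with linear syzygies. The map $S_1\otimes\tilde I_{d-1}\to\tilde I_d$ is a surjection of free modules, so these syzygies lift. Thus $\tilde I_{d-1}$ generates a flat family and $\tilde I$ lies in $G$.

Now suppose that $Y=X_\lambda$. By induction on length, assume that $\tilde I$ lies in $G$ modulo a socle element $\eps$ of the base. By (K2), the resulting deformation of $Y$ lifts to a deformation $\tilde Y$ over the whole base. The modules $\tilde I_d$ and $(I_{\tilde Y})_d$ differ by $\eps\varphi$ for a linear map $\varphi\colon V\to(S/I_\lambda)_d$. The \emph{defect} of a linear syzygy $\sum x_iv_i=0$ is $\sum x_i\varphi(v_i)$. Every defect lies in $I_{d+1}/S_1V$, which is spanned by $g_{d+1}$ monomials. We claim that all defects vanish. Given the claim, $\varphi$ is tangent to $\Hilb^\lambda$ by (K5), so $\tilde I$ lies in $G$.

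There is a linear map $\varphi'$ on $(I_\lambda)_{d-1}$ such that $\varphi(x_iy)=x_i\varphi'(y)$. When $s_{d-1}=0$, it is the difference between $\tilde I_{d-1}$ and $(I_{\tilde Y})_{d-1}$. When $g_{d+1}\le b-2$, apply Lemma~\ref{l:koszul} to each monomial $y$ with $E_0=\{0,\dotsc,b-1\}$. By (K5), the map $\varphi'$ extends to a homomorphism on the ideal generated by $(I_\lambda)_{d-1}$. We invert $x_0$ and also call this homomorphism $\varphi$. The claim follows when $\ell(\lambda)<d$.

When $\ell(\lambda)=d$, write $\lambda=(\eta,b^c)$, where $\eta$ is empty or $\eta=(\pi,a)$ with $a>b$. Put $y\coloneqq x_\eta x_b^{c-1}$. Each minimal generator of $I_\lambda$ in degree $d$ has the form $yx_l$ with $l\ge b$. By (K5), it remains to treat the syzygies $x_i\cdot yx_l=x_l\cdot yx_i$ for $i>l\ge b$. We first find $\theta\in(S/I_\lambda)[x_0^{-1}]$ such that
\begin{equation}\label{e:theta}
 \varphi(yx_i)\equiv x_ix_b^{c-1}\theta\pmod{I_\eta}\qquad\text{for all } i\ge b.
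\end{equation}
This is vacuous when $\eta=\varnothing$. Otherwise, (R2) offers three alternatives.

Suppose that $g_{d+1}\le a-b-2$. Lemma~\ref{l:koszul}, with $B=S/I_\eta$ and $E_0=\{b,\dotsc,a-1\}$, gives $\varphi(yx_i)\equiv x_i\beta$. For $c\ge2$, we also have $x_{b+1}\beta\equiv x_b^{c-1}\varphi(x_\eta x_{b+1})$, so $x_b^{c-1}$ divides $\beta$. This gives \eqref{e:theta}.

In the other two alternatives, the induction hypothesis provides a family $\tilde X$ in $\Hilb^\xi$ whose ideal contains $\tilde I_d$. We deduce that $\tilde I_d$ vanishes on a flat deformation of $X_\eta$. If $\xi<\eta$, this follows from Remark~\ref{r:trunc}, because $(\pi,(a-1)^{c+1})$ is the largest partition below $\eta$ with at most $d$ parts. If $\xi\ge\eta$, then $p_\lambda-p_\xi$ has degree less than $b$. By \eqref{e:stanley}, the monomial ideal of the special fibre of $\tilde X$ lies between $I_\lambda$ and $I_\eta$, so Lemma~\ref{l:core} applies. By the same lemma, $\tilde Y$ also contains a flat deformation of $X_\eta$, and the two deformations agree modulo $\eps$. Their difference is a homomorphism $\mathcal I_{X_\eta}\to\mathcal O_{X_\eta}$ that induces $\varphi$ modulo $I_\eta$. A lift $\theta$ of its value on $x_\eta$ satisfies \eqref{e:theta}.

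The elements $\delta_i\coloneqq\varphi(yx_i)-x_ix_b^{c-1}\theta$ lie in $(I_\eta/I_\lambda)[x_0^{-1}]$. This module is annihilated by $x_b^c$ and by every $x_j$ with $j>b$. For $i>b$, we claim that $x_b\delta_i=0$. This is clear for $c=1$. For $c\ge2$, we have $\delta_i=x_b^{c-1}\bigl(\varphi(x_\eta x_i)-x_i\theta\bigr)$, and the second factor lies in $I_\eta$ because $x_b$ is a nonzerodivisor modulo $I_\eta$. Therefore, the remaining defects $x_i\delta_l-x_l\delta_i$ vanish.
\end{proof}

\begin{remark}\label{r:binary}
If $\lambda^{e-1}=\lambda^e$, then $e$ is rigid, because $s_{e-1}=0$ and (R2) is vacuous. It follows that, if $d+1$ is binary and $d$ is flexible, then $d$ is binary for the same partition $\nu$.
\end{remark}

\subsection*{Removing the flexible degrees}
For a chain $C=(\mu^0>\mu^1>\dotsb)$, let $\Nest(C)$ be the nested Hilbert scheme of flags $\PP^m=X_0\supset X_1\supset\dotsb$ with $X_i$ in $\Hilb^{\mu^i}$. By (K1), it is the graded Hilbert scheme of a function whose sequence $\lambda^d$ runs through $C$ and repeats every member sufficiently often. In particular, $\Nest(C)$ is connected.

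\begin{theorem}\label{t:reduce}
Assume that $h$ satisfies Condition~1 and has chain $C$. Then $\HH^h$ is smooth if and only if $\Nest(C)$ is smooth.
\end{theorem}

\begin{proof}
By Remark~\ref{r:binary}, any two consecutive flexible degrees are binary for a common $\nu$. For each $\nu$ that arises, let $e$ be the last degree with $\lambda^e=(\nu,2)$, which is rigid. Let $e'$ be the first rigid degree after the last flexible pair belonging to $\nu$. Delete from $C$ the partitions $\lambda^d$ with $e<d<e'$, and call the resulting chain $C^\circ$. Proposition~\ref{p:rigid} gives a morphism $\HH^h\to\Nest(C^\circ)$. We show that both it and $\Nest(C)\to\Nest(C^\circ)$ are locally trivial with smooth nonempty fibres. The choices in different gaps between the retained degrees are independent.

Consider a single flexible degree $d$ between retained degrees, which carry subschemes $Y\supseteq X$. By regularity, $(I_Y)_d\subseteq(I_X)_d$ are subbundles of $S_d$. The possible $I_d$ are the subbundles of the correct rank between them, and they form a Grassmann bundle.

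Consider a gap $e<d<e'$, with subschemes $Y\supset X$ in degrees $e$ and $e'$. If $\lambda^{e'}=(\nu,1^N)$ with $N\ge0$, set $Z\coloneqq X$. Otherwise, since $e'-1$ is binary, $\lambda^{e'}$ is point-free and its ideal agrees with $I_\nu$ in degree $e'-1$. In that case, let $Z$ be the family in $\Hilb^\nu$ from Remark~\ref{r:trunc} and set $N\coloneqq0$. Put $r\coloneqq\ell(\nu)+N\le e+1$. The module $(I_Z/I_Y)_{\ge r}$ is generated in degree $r$, and its piece of degree $d$ is locally free of rank $d-r+1$. Locally on the base, it is therefore cyclic, killed by $m-1$ independent linear forms, and free over the remaining polynomial ring in two variables. The choices for $\HH^h$ in this gap form a nonempty graded Hilbert scheme in two variables, which is smooth by \cite[Theorem~1.1]{MS}. The choices for $\Nest(C)$ are flags of effective divisors on a line, and they form a product of projective spaces.
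\end{proof}

\section{Consecutive flexible degrees}

This section establishes that Condition~1 is necessary. Throughout, $d+2$ is a rigid degree and $\xi\coloneqq\lambda^{d+2}$. We work at a monomial ideal $I\in\HH^h$ that agrees with $L$ in degrees at least $d+2$. The spaces $V\coloneqq I_d$ and $W\coloneqq I_{d+1}$ lie in $I_\xi$.

\subsection*{Quadratic obstructions}
Identify $S/I$ with the span of the monomials outside $I$. The tangent space at $I$ is $\Hom_S(I,S/I)_0$. A map has \emph{weight} a Laurent monomial $\alpha$ if it sends each monomial $v$ to a multiple of $\alpha v$. By Proposition~\ref{p:rigid}, a tangent vector $\psi$ induces a homomorphism $\bar\psi\colon\mathcal I_{X_\xi}\to\mathcal O_{X_\xi}$. We evaluate such homomorphisms in $(S/I_\xi)[x_0^{-1}]$.

\begin{lemma}\label{l:second}
Let $\varphi$ and $\psi$ be tangent vectors of weights $\alpha$ and $\beta$ such that $\varphi$ vanishes in degree $d+2$ and $\psi$ vanishes in degree $d$. If $\HH^h$ is smooth at $I$, then there are a linear map $\chi\colon V\to(S/I)_d$ and a homomorphism $\theta\colon\mathcal I_{X_\xi}\to\mathcal O_{X_\xi}$, both of weight $\alpha\beta$, such that
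\begin{align}
 \chi(v)&=\theta(v)+\bar\psi(\varphi(v))&&\text{in $(S/I_\xi)[x_0^{-1}]$ for all $v\in V$},\label{e:one}\\
 x_i\chi(u)-x_j\chi(u')&\equiv\psi\bigl(x_i\varphi(u)-x_j\varphi(u')\bigr)&&\text{modulo $W$ whenever $x_iu=x_ju'$.}\label{e:two}
\end{align}
\end{lemma}

\begin{proof}
Smoothness extends $\eps\varphi+\delta\psi$ to a deformation over $\kk[\eps,\delta]/\langle\eps^2,\delta^2\rangle$. In degree $d$, it is spanned by elements $\tilde v=v+\eps\varphi(v)+\eps\delta\chi(v)$. The induced deformation of $X_\xi$ differs from the one given by $\delta\bar\psi$ by a term $\eps\delta\theta$. Equation~\eqref{e:one} says that $\tilde v$ vanishes on it. Equation~\eqref{e:two} says that $x_i\tilde u-x_j\tilde u'$ lies in the deformation of $W$. Both equations persist for the components of weight $\alpha\beta$.
\end{proof}

For a minimal generator $u$ of $I$ in degree $d$ and a monomial $z$ in $(I_\xi)_d\setminus V$, set
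\[
 D(u,z)\coloneqq\{x_iz\notin S_1V\mid x_iu\text{ has a divisor in $V$ other than }u\}.
\]
If $D(u,z)\subseteq W$, then sending $u$ to $z$ and the other minimal generators to zero defines a tangent vector $[u\to z]$. It vanishes in degrees at least $d+2$ because $S_2z\subseteq I$.

\begin{lemma}\label{l:socle}
Let $t$ be the smallest monomial in $(I_\xi)_{d+1}$. Suppose that $D(u,z)\subseteq W$ and $t\notin W$. Suppose also that $u=yx_j$, $y\in I_\xi$, $yx_i\in V$, and $x_iz\in D(u,z)$ for distinct positive indices $i$ and $j$. Then $\HH^h$ is singular at $I$.
\end{lemma}

\begin{proof}
The monomial $x_iz$ is a minimal generator and $t$ lies in the socle of $S/I$. Let $\psi$ send $x_iz$ to $t$ and the other generators to zero, so that $\bar\psi=0$. Assuming smoothness, apply Lemma~\ref{l:second} with $\varphi=[u\to z]$. By the minimality of $t$, neither $t/x_i$ nor $t/x_j$ lies in $I_\xi$. Writing $\theta(y)=c\,t/(x_ix_j)$, equation~\eqref{e:one} gives $\chi(yx_j)=c\,t/x_i$ and $\chi(yx_i)=c\,t/x_j$. Equation~\eqref{e:two} becomes $0\equiv t$ modulo $W$, a contradiction.
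\end{proof}

\begin{lemma}\label{l:point}
Suppose that $\xi=(\omega,1)$ and let $\gamma$ be the smallest monomial in $(I_\xi)_d$. Let $\varphi$ be a tangent vector of some weight that vanishes in degree $d+2$ and sends a monomial $u=yx_j\in V$ to $\gamma\notin V$, where $y\in I_\xi$. Then $\HH^h$ is singular at $I$ in each of these cases:
\begin{enumerate}
\item[\upshape(i)] $\ell(\omega)=d+1$ and $j\ge2$;
\item[\upshape(ii)] $\ell(\omega)=d$, $\varphi=[u\to\gamma]$, and some positive $i\ne j$ satisfies $yx_i\in V$, $x_ix_\omega\notin W$, and $x_ix_\omega/x_j\notin I_\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi$ send each monomial $\gamma x_0^n\in I$ to $x_\omega x_0^{d+n-\ell(\omega)}$ and the other monomials of $I$ to zero. This is a homomorphism for two reasons. First, multiplying a value by $x_l$ with $l\ge1$ lands in $I_\xi$. Second, a monomial $\gamma x_0^n/x_l$ with $l\ge1$ lies outside $I_\xi$, so it belongs to $I_e$ only when $\lambda^e\le\omega$, and then the values vanish from degree $e$ onward. We have $\bar\psi(\gamma)=x_\omega x_0^{d-\ell(\omega)}$. Assume smoothness and apply Lemma~\ref{l:second}.

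In case (i), $\chi(u)=0$ because $x_\omega/x_0$ is not a monomial. By \eqref{e:one}, the variable $x_j$ divides $x_\omega$ and $\theta(y)=-x_\omega/(x_0x_j)$. Since $j\ge2$, no monomial $x_1^nx_\omega/x_j$ lies in $I_\xi$. Thus $\theta(x_1^ny)$ is never represented by a polynomial. This is impossible for a global section of $\mathcal O_{X_\xi}(n+d-1)$ with $n$ large.

In case (ii), write $\theta(y)=c\,x_\omega/x_j$. Equation~\eqref{e:one} gives $\chi(u)=(c+1)x_\omega$ and $\chi(yx_i)=c\,x_ix_\omega/x_j$. Equation~\eqref{e:two} becomes $x_ix_\omega\equiv\psi(x_i\gamma)=0$, a contradiction.
\end{proof}

\begin{remark}\label{r:derive}
Suppose that $\xi=(\omega,1)$ with $\ell(\omega)=d+1$, and that $\gamma=x_\nu x_0^n$ for a nonempty point-free $\nu$ with $\nu<\lambda^d\le(\nu,\nu_*)$. Set $j\coloneqq\nu_*$. Twisting the block of $\nu$ by $x_j\mapsto x_j+\eps x_0$ gives a tangent vector at $L$ that vanishes in degree $d+2$ and sends $x_\nu x_jx_0^{n-1}$ to $\gamma$. By Lemma~\ref{l:point}(i), the scheme $\HH^h$ is singular at $L$.
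\end{remark}

\subsection*{Singular monomial ideals}
One of these criteria applies to every forbidden pair of degrees.

\begin{proposition}\label{p:sing}
If $d$ and $d+1$ are flexible, $d+2$ is rigid, and $d+1$ is not binary, then $\HH^h$ is singular.
\end{proposition}

\begin{proof}
Set $\lambda\coloneqq\lambda^d$, $\mu\coloneqq\lambda^{d+1}$, $b\coloneqq\lambda_*$, and $w\coloneqq g_{d+1}\ge1$. Let $z_0$ be the largest monomial of degree $d$ outside $L$. The largest monomials of degree $d+1$ outside $S_1L_d$ are $x_{b-1}z_0,\dotsc,x_0z_0$, so $s_d>0$ if and only if $w\ge b$.

When $s_{d-1}>0$, let $\kappa$ be the smallest partition with $\kappa\ge\lambda$ and $n\coloneqq d-\ell(\kappa)\ge1$. Then $x_\kappa x_0^n$ is a minimal generator of $L$. Either $\kappa=\lambda$, or $\lambda=(\rho,a^k,b)$ has $d$ parts and $\kappa=(\rho,a+1)$, where $a\ge b$. Twisting the block of $\kappa$ changes only the degrees below $d$.

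\smallskip
\emph{Case 1: $s_{d+1}=0$.} No partition with at most $d+1$ parts lies in the interval $[\xi,\mu)$. Hence, (R2) holds for $d+1$ and (R1) must fail. Applying the first paragraph in degree $d+1$, we obtain $s_d>0$ and $g_{d+2}=\mu_*-1\ge1$. Thus $\mu$ is point-free, $\xi=(\omega,1)$ with $\ell(\omega)=d+1$, and the smallest monomial $\gamma$ in $(I_\xi)_d$ lies in the socle of $S/L$.

There are a point-free $\nu\ge\mu$ and a minimal generator $u\ne x_\nu$ of degree $d$ in the block of $\nu$. If (R1) fails for $d$, take $u=x_\kappa x_0^n$ and let $\nu$ be $\kappa$ without its parts equal to $1$. If (R2) fails for $d$, take $u=x_\lambda$ and $\nu=(\pi,a)$.

We may arrange that some $x_j$ with $j\ge2$ divides $u/x_\nu$. If this does not already hold and $x_1$ divides $u/x_\nu$, twist the block of $\nu$ by $(x_1\,x_2)$, which keeps $\gamma$ outside the ideal. If $u/x_\nu$ is a power of $x_0$, twist by $(x_0\,x_2)$, which does not change $L_d$. Lemma~\ref{l:point}(i) now applies to $[u\to\gamma]$.

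\smallskip
From now on, assume that $s_{d+1}>0$. We specify $I$ in degrees at most $d$, always with $V\subseteq I_\xi$ and $\dim S_1V=\dim S_1L_d$. We may then form $W$ by adding any $w$ further monomials of $(I_\xi)_{d+1}$ to $S_1V$, and at least one monomial is left over. To meet the hypotheses on $W$ in Lemma~\ref{l:socle}, it suffices that $|D(u,z)|\le w$ and $t\notin D(u,z)\cup S_1V$.

\smallskip
\emph{Case 2: {\upshape(R2)} fails for $d$.} Write $\lambda=(\eta,b^c)$ with $\eta=(\pi,a)$, and set $\tau\coloneqq(\pi,(a-1)^{c+1})$. We have $w\ge a-b-1$, and either $\xi\le\tau$, $\xi=(\tau,1)$, or $\xi=(\tau,l,1)$ for some $l$. The last possibility is covered by Remark~\ref{r:derive} with $\nu=\eta$.

If $a>b+1$, keep $L$ in degrees at most $d$ and set $(i,j)\coloneqq(b+1,b)$. If $a=b+1$, twist the block of $\eta$ by $(x_a\,x_b)$ and set $(i,j)\coloneqq(b,a)$. In both situations, $u\coloneqq x_\eta x_j^c$ is a minimal generator, $y\coloneqq u/x_j$ lies in $I_\xi$, and $yx_i\in V$.

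Suppose that $\xi\le\tau$. The set $D(u,x_\tau)$ is $\{x_lx_\tau\mid b<l<a\}$ in the first situation and $\{x_bx_\tau\}$ in the second. Since $t\le x_0x_\tau$, Lemma~\ref{l:socle} applies.

Suppose that $\xi=(\tau,1)$. Then $\gamma=x_\eta x_0^c$ and $D(u,\gamma)$ is empty. Choose $W$ so that $x_ix_\tau\notin W$. The quotient $x_ix_\tau/x_j$ is either not a monomial or smaller than $x_\tau$, so Lemma~\ref{l:point}(ii) applies.

\smallskip
\emph{Case 3: {\upshape(R1)} fails for $d$, and $w\ge b\ge2$.} Twist the block of $\kappa$ by $(x_0\,x_2)$ and take $u\coloneqq x_\kappa x_2^n$. The set $D(u,z_0)$ contains $x_1z_0$ and is contained in $\{x_0z_0,\dotsc,x_{b-1}z_0\}\subseteq L_{d+1}$. Lemma~\ref{l:socle} applies with $W=L_{d+1}$ and $(i,j)=(1,2)$.

\smallskip
In the remaining cases, (R1) fails for $d$, and either $b=1$ or $w=b-1$. If $b=1$, write $\lambda=(\nu,1^N)$ with $\nu$ point-free. If $w=b-1$, then $s_d=0$ and $x_\mu=x_1z_0$; write $\mu=(\nu,1^N)$ with $\nu$ point-free. Thus $x_\nu=z_0$ for $b\ge3$ and $\lambda=(\nu,2)$ for $b=2$. When $\nu\ne\varnothing$, let $\omega$ be the largest partition below $\nu$ with $d+1$ parts.

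\smallskip
\emph{Case 4: $b\ge3$ and $\xi\le(\omega,1)$.} Use the twist and the generator $u$ from Case~3. Now $x_2u$ has no divisor in $V$ other than $u$. Hence, $D(u,z_0)$ omits $x_2z_0$ and has at most $w$ elements. If $\xi\le\omega$, then $t<x_\nu$ and Lemma~\ref{l:socle} applies. If $\xi=(\omega,1)$, then $\gamma=z_0$. Choosing $W\supseteq D(u,z_0)$, we apply Lemma~\ref{l:point}(i) to $[u\to z_0]$.

\smallskip
\emph{Case 5: $b\le2$, $\nu\ne\varnothing$, and $\xi\le(\omega,1)$.} Remark~\ref{r:derive} covers $\xi=(\omega,1)$, so we may assume that $t<x_\nu$. First twist the block of $\kappa$: use $(x_0\,x_1)$ if $b=1$, use $(x_0\,x_2)$ if $b=2$ and $\kappa\ne\lambda$, and do nothing otherwise. Then twist the block of $\nu$ by $(x_0\,x_2)$. The two blocks are nested or disjoint, so Lemma~\ref{l:block} permits this. Let $u$ and $z$ be the images of $x_\kappa x_0^n$ and $z_0$.

For $b=2$, the space $V$ meets the block of $\nu$ in the degree $d$ part of $x_\nu\langle x_0,x_3,\dotsc,x_{\nu_*}\rangle$, and $z/x_\nu$ is a power of $x_1$. The generator $u$ is $x_\nu x_0x_2^n$ or $x_\kappa x_2^n$, and $x_2u$ has no other divisor in $V$. Thus $D(u,z)=\{x_1z\}$, and Lemma~\ref{l:socle} applies with $(i,j)=(1,2)$.

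For $b=1$, the space $V$ meets the block in the degree $d$ part of $x_\nu\langle x_0,x_1^N,x_3,\dotsc,x_{\nu_*}\rangle$, and $z$ is $x_\nu x_1^{N-1}$ times a power of $x_2$. The generator $u$ is $x_1^n$ times the image of $x_\kappa$, so $x_2u/x_1\in V$. Thus $D(u,z)=\{x_2z\}$, and Lemma~\ref{l:socle} applies with $(i,j)=(2,1)$.

\smallskip
\emph{Case 6: $\nu=\varnothing$ or $\xi>(\omega,1)$.} If $w=b-1$, then $d+1$ satisfies both (R1) and (R2), contrary to assumption. Hence $\lambda=(\nu,1^N)$. Since $s_{d+1}>0$, we have $\mu=(\nu,1^{N'})$ with $N>N'\ge1$, and $t$ is $x_\nu x_1^{N''}$ times a power of $x_0$ with $N''\le N-2$. As $d+1$ is not binary, the partition $(\nu,2)$ occurs at most once among the $\lambda^e$. In particular, $m\ge2$.

Write $L\cap x_\nu R_\nu=x_\nu J$. Set $q\coloneqq d-\ell(\nu)\ge2$ and let $q_0\le q$ be the least positive integer with $x_2x_0^{q_0-1}\in J$. For $q_0\le e\le q$, let $N_e\le e+1$ be the codimension of $J_e$. These numbers weakly decrease because $(\nu,2)$ is not repeated. Moreover, $N_q=N$, and $s_{d-1}>0$ gives $N_{q-1}>N$ when $q_0<q$.

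We alter $J$ so that $x_2^q$ becomes a minimal generator. In degrees below $q_0$, twist the block of $(\nu,2)$ by $(x_0\,x_2)$; the result contains no power of $x_2$ and no monomial in $x_0,x_1$. In each degree $q_0\le e<q$, take all monomials of $\langle x_0x_1^{N_e-2},x_2,x_3,\dotsc\rangle\subseteq R_\nu$ except $x_2^e$. In degree $q$, take all monomials of $\langle x_0x_1^{N-1},x_2,x_3,\dotsc\rangle$. These spaces have the correct dimensions and are compatible with multiplication. For $u\coloneqq x_\nu x_2^q$ and $z\coloneqq x_\nu x_1^q$, we have $D(u,z)=\{x_1z\}$ and $t\notin D(u,z)\cup S_1V$. Lemma~\ref{l:socle} applies with $(i,j)=(1,2)$.
\end{proof}

\section{Completing the classification}

It remains to decide when $\Nest(C)$ is smooth. Since $\Nest(C)$ is connected, it is integral whenever it is smooth. The \emph{lexicographic flag} consists of the subschemes $X_\lambda$, and $o$ denotes the point $[1:0:\dotsb:0]$.

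\subsection*{Splitting off hypersurfaces}
Assume that $m\ge2$. Sort the members of $C$ after $(m+1)$ into groups according to their number $j_1>j_2>\dotsb>j_q$ of parts equal to $m$. Delete these parts. Form a chain $C_1$ by placing $(m+1)$ before the first group. For $i\ge2$, form $C_i$ by placing $(m+1)$ and $(m^{j_{i-1}-j_i})$ before the $i$-th group.

A \emph{junction} is a consecutive pair in $C$ whose members lie in different groups. It is \emph{good} if it satisfies (A1) and has $\mu'=\varnothing$ when $\lambda'$ ends in $1$. The chain $C$ is admissible if and only if all junctions are good and all $C_i$ are admissible.

\begin{lemma}\label{l:split}
If all junctions are good, then $\Nest(C)\cong\PP(S_{j_q})\times\prod_i\Nest(C_i)$. Otherwise, $\Nest(C)$ is singular.
\end{lemma}

\begin{proof}
By (K4), the ideal of each subscheme in a flag is the product of a form and the ideal of a residual subscheme of codimension at least $2$. Each form divides the previous one. Within a group, the forms coincide and the residual subschemes are nested. At a junction, let $g$ be the quotient of the forms, which has degree $k$, and let $Y'\in\Hilb^{\mu'}$ and $X'\in\Hilb^{\lambda'}$ be the residual subschemes. The required inclusion is $g\,I_{Y'}\subseteq I_{X'}$.

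The stated product is the closed subscheme $P$ of $\Nest(C)$ on which $g\in I_{X'}$ at every junction. Translating its factors independently, we find a point where no $Y'$ contains an associated point of the next $X'$. Near that point, $P$ coincides with $\Nest(C)$. It therefore suffices to show that $P=\Nest(C)$ exactly when all junctions are good.

Suppose that $\lambda'$ is nonempty and point-free. Let $g_0$ be the largest monomial of degree $k$ outside $I_{\lambda'}$, and let $\zeta$ be the tail of $\lambda'$ that appears in (A1). Then $(I_{\lambda'}:g_0)=I_\zeta$, and $(I_{\lambda'}:g)\subseteq I_\zeta$ for every monomial $g\notin I_{\lambda'}$ of degree $k$. For large $e$, multiplication gives a map of vector bundles
\[
 (S/I_{X'})_k\longrightarrow\Hom\bigl((I_{Y'})_e,(S/I_{X'})_{e+k}\bigr)
\]
on $\Hilb^{\mu'}\times\Hilb^{\lambda'}$. If some fibre has a kernel, then the Borel fixed point theorem and (K3) produce one with $X'=X_{\lambda'}$ and a monomial in the kernel. This forces $X_\zeta\subseteq Y'$ and $\mu'\ge\zeta$. Hence, at a good junction the map is injective on all fibres, and $g\in I_{X'}$ holds over any base. The same conclusion is trivial when $\lambda'$ or $\mu'$ is empty.

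At a junction that is not good, we modify the lexicographic flag to leave $P$. If $\lambda'$ is point-free and $\mu'\ge\zeta$, replace $g$ by $g_0$. If $\lambda'=(\omega,1)$ and $\mu'\ne\varnothing$, keep $g=x_m^k$ and let $X'$ be the union of $X_\omega$ and a point where $x_m\ne0$. Then translate the preceding factor so that $Y'$ contains this point.
\end{proof}

\subsection*{Points that move freely}
Two more sources of singularities account for the rest of (A2) and for (A3).

\begin{lemma}\label{l:degree}
If $C$ begins with $(m+1)>(m^k)>(\omega,1)$, where $2\le k<\ell(\omega)$ and $\omega_1<m$, then $\Nest(C)$ is singular.
\end{lemma}

\begin{proof}
Work at the lexicographic flag and set $X\coloneqq X_{(\omega,1)}$. Let $\varphi$ move the equation $x_m^k$ in the direction $x_mx_0^{k-1}$ and fix the other subschemes. Let $\psi$ move only $X$, by sending the minimal generator $x_m$ to $x_\omega x_0^{1-\ell(\omega)}$ and the other generators to zero. Both are tangent vectors, because $x_\omega$ lies in the socle of $\mathcal O_{X,o}$ and in all later ideals. If the flag were a smooth point, the computation of \eqref{e:one} would give a homomorphism $\theta\colon\mathcal I_X\to\mathcal O_X$ such that
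\[
 x_m\,\theta(x_m^{k-1})+x_\omega x_0^{k-\ell(\omega)}
\]
is the restriction of a form of degree $k$. This is absurd, as $x_m$ vanishes on $X$ and $k<\ell(\omega)$.
\end{proof}

\begin{lemma}\label{l:points}
Let $C$ begin with $(m+1)>(\nu,1^N)$, where $\nu$ is nonempty and point-free, $\nu_1<m$, $N\ge1$, and $\ell(\nu)+N\ge3$. Then $\Nest(C)$ is smooth if and only if $N=1$, $\nu=(b^c)$, every later member is $\nu$ or $\varnothing$, and $\nu$ is a member in case it equals $(2^2)$ or $(2^3)$.
\end{lemma}

\begin{proof}
By \cite[Theorem~A]{SS}, whose smoothness statement here is due to \cite{Ram23}, the scheme $\Hilb^{(b^c,1)}$ with $2\le b<m$ is smooth exactly when $(b^c)$ is neither $(2^2)$ nor $(2^3)$. The nested scheme for $(b^c,1)>(b^c)$ is the blow-up of $\Hilb^{(b^c)}\times\PP^m$ along the universal family. That family is a projective bundle over the universal $b$-plane, so the blow-up is smooth. It remains to show that smoothness implies the first three conditions.

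Assume that $\Nest(C)$ is smooth, and let $C^+$ be $C$ with $\nu$ inserted. The forgetful map $\Nest(C^+)\to\Nest(C)$ is a closed immersion; compare with \cite[Theorem~D]{Ram26}. Indeed, it is proper, and it is a monomorphism because members of $\Hilb^\nu$ have no closed associated points. It is an isomorphism near a flag whose $N$ extra points are isolated and avoid the members below $\nu$. Hence, it is an isomorphism, and we may assume that $\nu$ belongs to $C$.

Suppose that $N\ge2$. Keep the members from $\nu$ onward lexicographic. On the chart $x_0=1$, let $K\subset I_\nu$ be obtained by deleting the two minimal generators $x_\nu$ and $x_m$ from the set of monomials in $I_\nu$. Build the members above $\nu$ by adding $N-2$ distinct isolated points one at a time, then passing to $K+\langle x_m\rangle$ at $o$, and finally to $K$. The assignments $x_1x_\nu\mapsto x_\nu$ and $x_{\nu_*}x_\nu\mapsto x_m$ on minimal generators give two tangent vectors to this flag. Suppose that they extend jointly over $\kk[\eps,\delta]/\langle\eps^2,\delta^2\rangle$. The deformation of $I_\nu/K$ is free on lifts $e$ and $e'$ of $x_\nu$ and $x_m$. Modulo $\eps\delta$, we have
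\[
 x_1e=-\eps e,\qquad x_{\nu_*}e=-\delta e',\qquad x_1e'=x_{\nu_*}e'=0 .
\]
Thus $x_{\nu_*}x_1e=\eps\delta e'$ while $x_1x_{\nu_*}e=0$, a contradiction. Therefore $N=1$.

Let $B$ be the nested scheme obtained by deleting $(\nu,1)$ from $C$, and let $\mathcal X\subset B\times\PP^m$ be its universal subscheme of type $\nu$. Then $\Nest(C)=\PP(\mathcal I_{\mathcal X})$. This contains the complement of $\mathcal X$ as an open set, so $B$ is smooth. Let $P\in\mathcal X$ be the point given by the lexicographic flag and $o$. By (K3), near $P$ the ideal of $\mathcal X$ is generated by a linear coordinate $l$ and functions $f_i$ that do not involve $l$. One chart of $\PP(\mathcal I_{\mathcal X})$ has the equations $f_i=lT_i$ and $\sum a_iT_i=0$, where $(a_i)$ runs over the syzygies of the $f_i$ that do not involve $l$. Give $l$ weight $1$ and each $T_i$ weight $-1$. The fixed scheme of this torus action is $\mathcal X$, so $\mathcal X$ is smooth at $P$.

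It follows that $X_\nu$ is a local complete intersection at $o$. If $\nu$ had two distinct parts, then $X_\nu$ would have an embedded component through $o$. Hence $\nu=(b^c)$ with $c\ge2$, and $\mathcal X$ is defined on the universal $b$-plane by a form $F$ that specializes to $x_b^c$.

Suppose that $\nu$ is followed by a nonempty member $\xi$. If $\xi$ has a part equal to $b$, then (K4) factors $F$ into two forms that vanish at $P$. Otherwise, $x_b\in I_\xi$. Any derivative of $F$ along $B$ then restricts on $X_\xi$ to $\theta(x_b^c)=x_b^{c-1}\theta(x_b)$ for a homomorphism $\theta$, so it vanishes at $o$. In both cases $dF$ vanishes at $P$, contradicting the smoothness of $\mathcal X$.
\end{proof}

\begin{proposition}\label{p:nest}
The scheme $\Nest(C)$ is smooth if and only if $C$ is admissible.
\end{proposition}

\begin{proof}
We use induction on $m$. For $m=1$, every chain is admissible and $\Nest(C)$ is a product of projective spaces. For $m\ge2$, Lemma~\ref{l:split} reduces us to chains that begin with $(m+1)>(m^k)>\lambda$ or with $(m+1)>\lambda$, where all parts of $\lambda$ are less than $m$.

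Consider the first kind. If $k=1$, then $\Nest(C)$ is a fibre bundle over the space of hyperplanes. Its fibre is the nested scheme of the chain $(m)>\lambda>\dotsb$ in $\PP^{m-1}$. If $k\ge2$, $\lambda$ ends in $1$, and $k<\ell(\lambda)-1$, then (A2) fails and Lemma~\ref{l:degree} applies. In all other cases, (K1) or (K3) shows that the forms of degree $k$ vanishing on a member of $\Hilb^\lambda$ give a nonzero vector bundle. Thus $\Nest(C)$ is a projective bundle over the nested scheme obtained by deleting $(m^k)$. Neither reduction affects admissibility.

Consider the second kind. The case $\lambda=\varnothing$ is trivial. Suppose that $\lambda$ is point-free or equals $(b,1)$ with $b\ge2$. By (K3), taking the linear span makes $\Nest(C)$ a fibre bundle over a Grassmannian. The fibre is the nested scheme for the same partitions in a smaller projective space, and admissibility is unaffected. Suppose that $\lambda=(1^N)$. Cheah~\cite{Che} proves that a nested Hilbert scheme of points on a smooth variety of dimension $m\ge2$ is smooth exactly when its positive lengths are $(N)$ or $(N,N-1)$, and $m=2$ or $N\le3$. This is (A3)(a). For every other $\lambda$, Lemma~\ref{l:points} gives exactly (A3)(c).
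\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Suppose that Condition~1 fails. Choose the largest $d$ such that $d$ and $d+1$ are flexible and $d+1$ is not binary. If $d+2$ were flexible, then it would be binary, and so would $d+1$ by Remark~\ref{r:binary}. Hence $d+2$ is rigid, and Proposition~\ref{p:sing} shows that $\HH^h$ is singular. When Condition~1 holds, Theorem~\ref{t:reduce} and Proposition~\ref{p:nest} show that $\HH^h$ is smooth precisely when the chain of $h$ is admissible.
\end{proof}

\end{document}
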